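\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Sf{\mathbb{S}}
\def\eps{\varepsilon}
\def\id{{\rm id}}
\def\WF{{\rm WF}}
\def\vol{{\rm vol}}
\def\Cj{\mathsf{C}}
\def\proof{\noindent{\textbf{Proof. }}}
\def\QED{\hfill {$\square$}\goodbreak \medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{A smooth closing lemma for $K$-magnetic geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a $C^\infty$ closing lemma for the motion of a charge on a surface in which only the magnetic field is perturbed. The metric and the total flux are kept fixed. For a generic smooth function $K$ on the round sphere, of arbitrary sign, the closed $K$-magnetic geodesics are dense in the region of phase space where the speed exceeds a threshold. The same holds at low speeds for a generic nowhere vanishing field on any closed oriented Riemannian surface other than the torus. The proof combines the Weyl law of embedded contact homology with a microlocal study of invariant measures that carry no current.
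\end{abstract}

\section{Introduction}

A particle with unit mass and charge, confined to an oriented Riemannian surface $\Sigma$ and subject to a magnetic field of intensity $K:\Sigma\to\R$, obeys the equation
\begin{equation}
\label{eq:motion}
\nabla_{\gamma'}\gamma'=K(\gamma)\,J\gamma',
\end{equation}
where $J$ is the rotation by a right angle. On the round sphere $\Sf^2\subset\R^3$ this becomes
$$
\gamma''+|\gamma'|^2\gamma=K(\gamma)\,\gamma\wedge\gamma'.
$$
The solutions of (\ref{eq:motion}) are the {\em $K$-magnetic geodesics}. Each of them has a constant speed $c$ and geodesic curvature $K/c$.

Arnol'd asked for closed solutions with prescribed speed \cite{A}. On the round sphere, Schneider \cite{S} found two embedded ones at every speed when $K>0$. Musina and Zuddas \cite{MZ} dropped the sign condition for large $c$. They showed that each stable critical point of
\begin{equation}
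\label{eq:Mel}
F_K(n)=\int_{\{p\,\cdot\, n>0\}}K(p)\,dA_p,\qquad n\in\Sf^2,
\end{equation}
produces an embedded solution, so that suitable fields have many of them. Sign-changing fields matter here, because a field without monopoles has zero flux. For other surfaces and other ranges of speeds we refer to \cite{AB,ABM,G}.

Closed solutions can be abundant in a much stronger sense, which goes back to Poincar\'e. For (\ref{eq:motion}) his question reads as follows.
\begin{equation*}\tag{$\mathcal P$}
\text{\em Are the closed $K$-magnetic geodesics dense in phase space, for generic $K$?}
\end{equation*}
The curves are now allowed to intersect themselves.

Let us recall the known results in this direction. Pugh and Robinson \cite{PR} closed recurrent orbits by $C^2$-small changes of a Hamiltonian. Irie \cite{I1} proved the $C^\infty$ closing lemma for Reeb flows in dimension three; see \cite{C} for Finsler metrics and \cite{CEP} for stable hypersurfaces. These results allow perturbations that are localized in phase space. For perturbations defined on the base, Rifford \cite{R} closed geodesics by $C^1$-small changes of the metric. Closed geodesics of a $C^\infty$-generic metric on a surface are dense, and even equidistributed, in the surface \cite{I1,LS}. In nearly integrable systems, Xue \cite{X} obtained closed orbits that become dense as the size of the perturbation tends to zero. Miranda \cite{M} proved the Kupka--Smale theorem for magnetic flows on surfaces. We know of no smooth closing lemma in which only $K$ is changed.

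There are two obstacles. A change of $K$ near a point affects the orbits through that point in all directions. Moreover, Irie's argument detects closed orbits through a change of the contact volume, and a change of $K$ that preserves the flux does not change this volume.

In this paper we answer ($\mathcal P$) affirmatively in the two classical regimes of Arnol'd's problem. The first is the regime of \cite{MZ}: high speeds on the round sphere, with any flux and no sign condition. The second is that of low speeds and nowhere vanishing fields, on any closed oriented surface other than the torus and for any metric. The statements are Theorems \ref{T:high} and \ref{T:low}, in Sections \ref{S:high} and \ref{S:low}. Density is obtained on individual energy levels, and not just in the limit $c\to\infty$ or $c\to0$. The thresholds on the speed depend on $K$. Intermediate speeds and the torus are not covered.

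The proof has three steps. In Section \ref{S:balanced} we find, for generic $K$, an invariant measure that carries no current and is supported in the closure of the nondegenerate closed orbits. We do this by differentiating a Weyl law, an idea due to Marques, Neves and Song \cite{MNS} and brought to Reeb flows by Irie \cite{I2}. The uniqueness results for invariant distributions and measures in \cite{F,BLP,H} require knowledge of their projection to $\Sigma$, which we do not have.

In Section \ref{S:conjugate} we study the singularities of this measure instead. They are carried from a point to its conjugate points by the flow. The absence of current also carries them from a unit vector to the opposite one. A related mechanism appears in the study of the X-ray transform with conjugate points by Monard, Stefanov and Uhlmann \cite{MSU}. If these two maps generate a group all of whose orbits are dense, then the closed orbits must be dense.

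Finally, we prove that the group has this property in both regimes. We use the well-known principle that expansion makes minimality robust, see for instance \cite{HN}. At high speeds one of the generators is governed by the function (\ref{eq:Mel}).

\bigskip
{\small
\noindent{\bf Notation.}\\
The surface $\Sigma$ is closed, connected and oriented. It has a fixed smooth metric, with area form $dA$ and Gauss curvature $\kappa$. We write $\pi:M\to\Sigma$ for the unit tangent bundle and $z=(x,v)$ for its points. Functions and forms on $\Sigma$ are identified with their pull-backs to $M$.

Let $X$ be the geodesic vector field, $V$ the generator of the rotations of the fibres, and $H=[V,X]$. Then $[V,H]=-X$. The coframe $(\alpha,\eta,\psi)$ dual to $(X,H,V)$ satisfies
$$
\alpha=\langle v,d\pi\rangle,\quad \eta=\langle Jv,d\pi\rangle,\quad
d\alpha=\psi\wedge\eta,\quad d\eta=\alpha\wedge\psi,\quad d\psi=-\kappa\,\alpha\wedge\eta .
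$$

\medskip\noindent{\bf Magnetic flows.}
For $\Phi\in\R$ we put $\mathcal K_\Phi=\{K\in C^\infty(\Sigma)~|~\int K\,dA=\Phi\}$. This is a Baire space in the $C^\infty$ topology. After rescaling time, the solutions of (\ref{eq:motion}) with speed $c$ are the orbits of the flow $\varphi_t$ of
$$
G_f=X+fV,\qquad f=K/c.
$$
The field $G_f$ preserves $\alpha\wedge\eta\wedge\psi$ and spans the kernel of $\omega_f=d\alpha-f\,dA=(\psi-f\alpha)\wedge\eta$. Put $q_f=\kappa+f^2-Hf$. Cartan's formula gives $L_{G_f}\eta=\psi-f\alpha$ and $L_{G_f}(\psi-f\alpha)=-q_f\eta$. Hence, for any $W\in T_zM$, the function $y(t)=\eta(d\varphi_tW)$ solves the Jacobi equation
\begin{equation}
\label{eq:Jacobi}
y''+q_f(\varphi_tz)\,y=0.
\end{equation}
A closed orbit of minimal period $T$ is {\em nondegenerate} if (\ref{eq:Jacobi}) has no nonzero $T$-periodic solution. Equivalently, $1$ is not an eigenvalue of its linearized return map. Such orbits persist under small changes of $f$. We denote by $P_f\subset M$ the closure of the union of the nondegenerate closed orbits.

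\medskip\noindent{\bf Contact vector fields.}
The plane field $\xi=\ker\eta$ is spanned by $G_f$ and $V$. It is a contact structure that does not depend on $f$. For $h\in C^\infty(M)$, the unique vector field that preserves $\xi$ and has $\eta(Y_h)=h$ is
\begin{equation}
\label{eq:Yh}
Y_h=hH-(Vh)X+(Xh)V,\qquad\text{and}\qquad [V,Y_h]\equiv-(h+V^2h)X \mod V.
\end{equation}
In particular, for $F\in C^\infty(\Sigma)$ we have
\begin{equation}
\label{eq:YF}
Y_{XF}=(XF)H-(HF)X+(X^2F)V .
\end{equation}
Identify $(x,v)$ with the ray of covectors through $\langle Jv,\cdot\rangle$. Since $XF=\langle J\nabla F,Jv\rangle$, the flow of $Y_{XF}$ is the natural action on these rays of the flow of $J\nabla F$.
}

\section{Balanced measures}
\label{S:balanced}

We say that $f$ is {\em of contact type} if $\omega_f$ has a primitive $\lambda$ such that $\lambda(G_f)$ vanishes nowhere. Then $\lambda$ is a contact form, with Reeb field $G_f/\lambda(G_f)$. If $\chi(\Sigma)\neq0$, there is a standard candidate for $\lambda$, see \cite{B}. Put $a_f=\int f\,dA/(2\pi\chi(\Sigma))$, and use the Green operator to choose a $1$-form $\theta_f$ on $\Sigma$, linear and continuous in $f$, with $d\theta_f=(f-a_f\kappa)\,dA$. Then
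\begin{equation}
\label{eq:primitive}
\lambda=\alpha-\theta_f+a_f\psi\qquad\text{satisfies}\qquad d\lambda=\omega_f,\quad \lambda(G_f)=1-\theta_f(v)+a_ff .
\end{equation}

\begin{Definition}
A probability measure $\mu$ on $M$ is {\em balanced} for $f$ if it is invariant under the flow of $G_f$ and $\int\beta_x(v)\,d\mu(x,v)=0$ for every smooth $1$-form $\beta$ on $\Sigma$.
\end{Definition}

The Liouville measure is balanced, but there may be many others. For $f=0$, any closed geodesic travelled in both directions gives one. In this section we show that $P_f$ generically supports a balanced measure. We start with a standard perturbation.

\begin{Lemma}
\label{L:nondeg}
Any closed orbit of $G_f$ is a nondegenerate closed orbit of $G_{\tilde f}$, for some $\tilde f$ that has the same integral as $f$ and is arbitrarily $C^\infty$-close to it.
\end{Lemma}

\proof
Let $\gamma$ be the projection of the orbit to $\Sigma$. Two branches of $\gamma$ through one point are either transverse or have opposite velocities. In the latter case their curvature vectors are opposite, so the intersection is isolated if $f\neq0$ at that point. If $f$ vanishes all along $\gamma$, then $\gamma$ is a closed geodesic and all its branches are transverse. In every case $\gamma$ has an arc that meets no other part of $\gamma$.

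We can therefore find $b\in C^\infty(\Sigma)$ that vanishes on $\gamma$ and whose normal derivative $\chi=Hb$ along $\gamma$ is nonnegative and not identically zero. By adding a function supported away from $\gamma$ we arrange that $\int b\,dA=0$. The orbit is unchanged when $f$ is replaced by $f+\sigma b$, and (\ref{eq:Jacobi}) becomes $y''+(q_f-\sigma\chi)y=0$.

The values $\sigma\in\mathbb C$ for which this equation has a nonzero periodic solution are the zeros of an entire function. All of them are real: multiplying by $\bar y$ and integrating gives ${\rm Im}\,\sigma\int\chi|y|^2=0$, and $y$ cannot vanish on an interval. Thus they are isolated, and any small real $\sigma\neq0$ will do.
\QED

Next we recall what we need from embedded contact homology. Fix a cooriented contact structure on a closed connected $3$-manifold. For a contact form $\lambda$ defining it, let $\vol(\lambda)=|\int\lambda\wedge d\lambda|$. Let $\mathcal A(\lambda)$ be the set of finite sums of periods of closed Reeb orbits, including $0$. There are functions $c_k$, $k\ge1$, on the set of these forms, and numbers $I_k\to\infty$, with the following properties.
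\begin{itemize}
\item[$E1)$] $c_k(\lambda)\in\mathcal A(\lambda)$, and $\mathcal A(\lambda)$ has Lebesgue measure zero.
\item[$E2)$] $c_k(e^u\lambda)$ is continuous in $u$ for the $C^0$ topology, and $c_k(e^u\lambda)\ge c_k(\lambda)$ if $u\ge0$.
\item[$E3)$] $c_k(\lambda)^2/I_k\to\vol(\lambda)$ as $k\to\infty$.
\end{itemize}
Property $E3)$ is the Weyl law of Cristofaro-Gardiner, Hutchings and Ramos \cite{CHR}. All three properties are collected in \cite[Section 2]{I1}.

\begin{Lemma}
\label{L:monotone}
Let $\lambda_t$, $0\le t\le t_1$, be a smooth path of contact forms on a closed connected $3$-manifold. Assume that $\int_\gamma\partial_t\lambda_t>0$ for every $t$ and every closed Reeb orbit $\gamma$ of $\lambda_t$. Then $\vol(\lambda_{t_1})\ge\vol(\lambda_0)$.
\end{Lemma}

\proof
A Lie derivative of $\lambda_t$ has zero integral over each closed Reeb orbit of $\lambda_t$. By Gray's theorem we may thus assume that $\lambda_t=e^{u_t}\lambda_0$. In view of $E3)$, it is enough to show that each continuous function $t\mapsto c_k(\lambda_t)$ is nondecreasing. We prove that $c_k(\lambda_t)\ge c_k(\lambda_0)$ for small $t>0$. The same argument applies at any other starting time, and this suffices.

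Fix $T>c_k(\lambda_0)$. Let $Q$ be the union of the closed orbits of $\lambda_0$ with period at most $T$, which is compact. Let $R$ and $\phi_s$ be the Reeb field and the Reeb flow of $\lambda_0$, and put $u=\partial_tu_t|_{t=0}$. By compactness, the integrals of $u$ over these orbits have a positive lower bound. Hence, for large $\tau$,
$$
\bar u=\frac1\tau\int_0^\tau u\circ\phi_s\,ds>0\quad\text{on $Q$}.
$$
We have $\bar u=u+Rg$, where $g=\frac1\tau\int_0^\tau(\tau-s)\,u\circ\phi_s\,ds$. Let $\Psi_t$ be the contact flow with Hamiltonian $g$ with respect to $\lambda_0$. Then $\Psi_t^*\lambda_t=e^{tw_t}\lambda_0$, where $w_t$ is smooth in $t$ and $w_0=\bar u$. The function $s\mapsto c_k(\Psi_s^*\lambda_t)$ is continuous and takes values in the null set $\mathcal A(\lambda_t)$, so it is constant.

Choose $\chi$ with $0\le\chi\le1$, equal to $1$ near $Q$ and supported in $\{\bar u>0\}$. For small $t>0$ we have $\chi w_t\ge0$, and therefore
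$$
c_k(\lambda_t)=c_k(e^{tw_t}\lambda_0)\ge c_k(e^{t(1-\chi)w_t}\lambda_0).
$$
The forms $e^{st(1-\chi)w_t}\lambda_0$, $0\le s\le1$, converge smoothly to $\lambda_0$ as $t\to0$, uniformly in $s$. So, for small $t$, their closed orbits of period at most $T$ lie in the interior of $\{\chi=1\}$, and are orbits of $\lambda_0$. The values of $c_k$ on these forms are less than $T$, and hence belong to $\mathcal A(\lambda_0)$. They are then independent of $s$, that is, $c_k(e^{t(1-\chi)w_t}\lambda_0)=c_k(\lambda_0)$.
\QED

\begin{Lemma}
\label{L:balanced}
Let $\mathcal N\subset\mathcal K_\Phi$ be an open set of functions of contact type. For every $f$ in a residual subset of $\mathcal N$ there is a balanced measure supported in $P_f$.
\end{Lemma}

\proof
Let $\{B_j\}$ be a countable base of open sets of $M$. The sets $\mathcal U_j=\{f\in\mathcal N~|~P_f\cap B_j\neq\emptyset\}$ are open, so their boundaries are nowhere dense. Take $f\in\mathcal N$ outside all these boundaries. By Lemma \ref{L:nondeg},
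\begin{equation}
\label{eq:usc}
\text{if $B_j\cap P_f=\emptyset$, then no closed orbit of any $\tilde f\in\mathcal N$ near $f$ meets $B_j$.}
\end{equation}

Suppose that $P_f$ supports no balanced measure. The invariant probability measures supported in $P_f$ form a compact convex set, possibly empty. Its image in the dual of the space of $1$-forms does not contain $0$. By the Hahn--Banach theorem there is a $1$-form $\beta$ on $\Sigma$ such that $\int\beta(v)\,d\mu>1$ for all these measures.

Choose a form $\lambda$ and a sign $\sigma=\pm1$ with $d\lambda=\sigma\omega_f$ and $\lambda(G_f)>0$. Write $d\beta=b\,dA$, and put
$$
\lambda_t=\lambda+t\beta,\qquad f_t=f-\sigma tb\in\mathcal K_\Phi .
$$
Then $d\lambda_t=\sigma\omega_{f_t}$. For small $t$ we have $0<\lambda_t(G_{f_t})\le\Lambda$, with $\Lambda$ independent of $t$. Since $\beta(v)$ has zero mean on each fibre,
$$
\frac{d}{dt}\int_M\lambda_t\wedge d\lambda_t=2\int_M\beta\wedge d\lambda_t=2\sigma\int_M\beta(v)\,\alpha\wedge\psi\wedge\eta=0 .
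$$

We claim that, for small $t$, every closed orbit $\gamma$ of $G_{f_t}$ satisfies $\int_\gamma\beta>{\rm length}(\gamma)$. Otherwise, the probability measures carried by a sequence of orbits violating this, with $t\to0$, accumulate at a measure $\mu$ that is invariant for $f$ and has $\int\beta(v)\,d\mu\le1$. By (\ref{eq:usc}) it is supported in $P_f$, against the choice of $\beta$.

Since $\int_\gamma\lambda_t\le\Lambda\,{\rm length}(\gamma)$, the path $e^{-t/\Lambda}\lambda_t$ satisfies the assumption of Lemma \ref{L:monotone} for small $t\geq 0$. But its volume $e^{-2t/\Lambda}\vol(\lambda)$ is strictly decreasing, a contradiction.
\QED

\section{Conjugate points}
\label{S:conjugate}

Assume that $q_f>0$. Then every nonzero solution of (\ref{eq:Jacobi}) has zeros in both time directions, and they are simple. Let $\tau(z)$ be the first positive zero of $\eta(d\varphi_tV(z))$. This is the first time at which $d\varphi_t$ carries $\xi_z$ to $\xi$, and it depends smoothly on $z$. We introduce the {\em conjugate point map} and the {\em flip},
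$$
\Cj_f(z)=\varphi_{\tau(z)}(z),\qquad \iota(x,v)=(x,-v).
$$
The map $\Cj_f$ is a diffeomorphism, whose inverse is obtained by running the flow backwards. Both maps preserve $\xi$; for the first one, note that $d\Cj_f=d\varphi_\tau+G_f\otimes d\tau$. We denote by $\Gamma_f$ the group they generate. A group of diffeomorphisms is {\em minimal} if its only closed invariant sets are $\emptyset$ and $M$.

The next lemma uses the basic properties of the wave front set \cite[Chapter 8]{Ho} and of elliptic Fourier integral operators \cite[Section 25.3]{Ho}.

\begin{Lemma}
\label{L:WF}
Assume that $q_f>0$ and let $\mu$ be a balanced measure. Let $m$ be its distributional density with respect to $\alpha\wedge\eta\wedge\psi$, and put $Z=\{z\in M~|~\eta_z\in\WF(m)\}$. Then
\begin{itemize}
\item[$i)$] $Z$ is closed and $\Cj_f(Z)=Z$;
\item[$ii)$] if $Z=\emptyset$, then $m$ is smooth;
\item[$iii)$] $\iota(Z)=Z$.
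\end{itemize}
\end{Lemma}

\proof
The set $\WF(m)$ is closed. It is symmetric under $\zeta\mapsto-\zeta$, because $m$ is real. Since $G_fm=0$, it consists of covectors that annihilate $G_f$, and it is invariant under the cotangent lift of $\varphi_t$. The lift of $\varphi_{\tau(z)}$ carries the line $\R\eta_z$ to $\R\eta_{\Cj_f(z)}$, which proves $i)$.

If $\zeta\in\WF(m)$, its kernel is spanned by $G_f$ and a vector $W$. The function $\eta(d\varphi_tW)$ vanishes at some time $t$. At that time $\zeta$ has been carried to a multiple of $\eta$, so $Z\neq\emptyset$. This proves $ii)$.

To prove $iii)$, let $z=(x,v)$ and suppose that $\iota(z)\notin Z$. We have to show that $z\notin Z$. Put $p=\langle Jv,\cdot\rangle\in T^*_x\Sigma$. Choose a $1$-form $\beta$ with $\beta_x(v)\neq0$, regarded as a function on $M$. Choose also a cut-off function $\chi$ equal to $1$ near $z$ and supported in a small flow box $U$. As $\mu$ is balanced, we have $\pi_*(\beta\mu)=0$, that is,
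$$
\pi_*(\chi\beta\mu)=-\pi_*\big((1-\chi)\beta\mu\big).
$$
The covector $p$ can lie in the wave front set of the right-hand side only if $\pi^*p\in\WF((1-\chi)m)$ at some point $(x,w)$. This requires $0=\pi^*p(G_f)=\langle Jv,w\rangle$, so that $w=\pm v$. But $1-\chi$ vanishes near $(x,v)$, while at $(x,-v)$ we have $\pi^*p=-\eta\notin\WF(m)$. Therefore
\begin{equation}
\label{eq:regular}
p\notin\WF\big(\pi_*(\chi\beta\mu)\big).
\end{equation}

Let $\varrho:U\to\R^2$ be the projection along the orbits. On $U$ we have $m=\varrho^*m_0$ for a distribution $m_0$. Thus $\pi_*(\chi\beta\mu)=\mathcal Tm_0$, where $\mathcal T=\pi_*\circ\chi\beta\circ\varrho^*$. Since $V$ and $G_f$ are independent, $(\pi,\varrho)$ embeds $U$ as a hypersurface of $\Sigma\times\R^2$. The kernel of $\mathcal T$ is a smooth density on this hypersurface, and it does not vanish at the image of $z$.

Hence $\mathcal T$ is a Fourier integral operator. Its canonical relation consists of the pairs of nonzero covectors $(p',\zeta')$ such that $\pi^*p'=\varrho^*\zeta'$ at a point $(x',v')\in U$. This common covector annihilates $V$ and $G_f$, so it equals $s\eta$ with $s\neq0$. The projection of the relation to $T^*\Sigma$ is therefore
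$$
(x',v',s)\longmapsto\big(x',\,s\langle Jv',\cdot\rangle\big),
$$
which is a diffeomorphism onto an open cone. The two projections of a canonical relation pull back the symplectic forms to the same form, so the other projection is a local diffeomorphism too. It is injective if $U$ is small.

Thus $\mathcal T$ is associated with a canonical graph, and it is elliptic at the point $(p,\zeta)$ with $\varrho^*\zeta=\eta_z$. Now (\ref{eq:regular}) gives $\zeta\notin\WF(m_0)$, and so $\eta_z\notin\WF(m)$.
\QED

We call $f$ {\em admissible} if it is of contact type, $q_f>0$, and $\Gamma_f$ is minimal. The following criterion does not involve any small parameter.

\begin{Lemma}
\label{L:criterion}
Let $\mathcal N\subset\mathcal K_\Phi$ be an open set of admissible functions. Then $P_f=M$ for every $f$ in a residual subset of $\mathcal N$.
\end{Lemma}

\proof
Let $f$ and $\mu$ be given by Lemma \ref{L:balanced}, and suppose that $P_f\neq M$. The density $m$ vanishes on the open set $M\setminus P_f$, so $Z\neq M$. By Lemma \ref{L:WF} and minimality, $Z$ is empty and $m$ is a smooth first integral.

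At a point of a nondegenerate closed orbit, $dm$ annihilates $G_f$ and is fixed by the linearized return map. Hence it vanishes. So $dm=0$ on $P_f$, and of course $dm=0$ outside $P_f$. Thus $m$ is constant, and the constant is $0$. This is impossible for a probability measure.
\QED

\subsection{Minimal groups}
\label{SS:minimal}

In both our regimes, $\Gamma_f$ contains two maps close to the identity whose leading terms are vector fields of the form $Y_h$ and $Y_{XF}$. Here we show how such maps yield minimality.

We embed $M$ in a Euclidean space and use the convergence of Euler's method in the following form. If $D_j$ are diffeomorphisms, $Y$ is a smooth vector field and $\eps_j\to0^+$, then
\begin{equation}
\label{eq:Euler}
\frac{D_j-\id}{\eps_j}\to Y\ \text{ in $C^1$}\quad\Longrightarrow\quad D_j^{\lfloor t/\eps_j\rfloor}\to\exp(tY)\ \text{ in $C^1$, for every $t\in\R$.}
\end{equation}
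The $C^1$ statement follows by applying the usual $C^0$ statement to the tangent maps.

Given $h\in C^\infty(M)$ and $F\in C^\infty(\Sigma)$, let $\mathcal G$ be the closure, among $C^1$ diffeomorphisms, of the group generated by the flows of $Y_h$ and $Y_{XF}$. Let $\mathfrak g$ be the set of smooth vector fields whose flows lie in $\mathcal G$. By (\ref{eq:Euler}), applied to compositions of two flows, $\mathfrak g$ is a linear space. We write $g_t$ for the flow of $Y_h$, and note that $g_t^*Y_{XF}\in\mathfrak g$ for all $t$. Consider the following conditions.
\begin{itemize}
\item[$M1)$] Every orbit of $\mathcal G$ contains a point at which $\mathfrak g$ spans the tangent space.
\item[$M2)$] For some $z\in M$, every element of $SL(\xi_z)$ is the restriction of $dg(z)$ for some $g\in\mathcal G$ that fixes $z$.
\item[$M3)$] The function $F$ has a regular closed level curve at which the period of $J\nabla F$ has nonzero derivative with respect to the level.
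\end{itemize}

\begin{Lemma}
\label{L:minimal}
Assume $M1)$, $M2)$ and $M3)$. Let $\Gamma_j$ be groups of diffeomorphisms of $M$. Assume that there are $D_j,D'_j\in\Gamma_j$ and $\eps_j,\eps'_j\to0^+$ such that
$$
(D_j-\id)/\eps_j\to Y_h,\qquad (D'_j-\id)/\eps'_j\to Y_{XF}\qquad\text{in $C^1$.}
$$
Then $\Gamma_j$ is minimal for all large $j$.
\end{Lemma}

\proof
Each $g\in\mathcal G$ satisfies $g^*\eta=\rho_g\eta$ for a positive function $\rho_g$, and $g^*d\eta=\rho_g\,d\eta$ on $\xi$.

If three fields in $\mathfrak g$ are independent at a point, the compositions of their flows for times in $[-1,1]$ move that point over a neighbourhood. So $M1)$ implies that all orbits are open, and $\mathcal G$ is transitive. Finitely many translates of one such neighbourhood cover $M$. Hence there is $\Lambda$ such that any point can be sent to any other by some $g\in\mathcal G$ with $\rho_g\le\Lambda$.

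By $M3)$, the differential of the flow of $J\nabla F$ is unbounded. Thus the factors $\rho$ of the flow of $Y_{XF}$ take arbitrarily small values. Let $z$ be the point in $M2)$. Composing on both sides with elements as above, and then taking the inverse, we find $g\in\mathcal G$ with $g(z)=z$ and $\rho:=\rho_g(z)>1$. The determinant of $dg(z)$ on $\xi_z$ is $\rho$. Thanks to $M2)$, we may assume that $dg(z)=\sqrt\rho\,\id$ on $\xi_z$. As $dg(z)$ acts on $T_zM/\xi_z$ by the factor $\rho$, all its eigenvalues exceed $1$.

Taking powers and conjugates of $g$, we find near every point an element of $\mathcal G$ that stretches all vectors by a factor greater than $2$. By compactness and transitivity, there are $r>0$ and a finite set $S\subset\mathcal G$ such that
\begin{itemize}
\item[$a)$] for every $w\in M$, some $g\in S$ has $\|dg^{-1}\circ g\|<\frac12$ on the closed ball $\overline B(w,r)$;
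\item[$b)$] for every $w,w'\in M$, some $g\in S$ has ${\rm dist}(g(w),w')<r$.
\end{itemize}
These properties survive a small $C^1$ perturbation of the elements of $S$. By (\ref{eq:Euler}), they hold for a finite subset of $\Gamma_j$ when $j$ is large.

Let $U\neq\emptyset$ be open and invariant under such a group $\Gamma_j$. If $U$ contains a ball $B(w,s)$ with $s\le r$, then by $a)$ it contains $g(B(w,s))\supset B(g(w),2s)$. Iterating, we see that $U$ contains a ball of radius $r$. By $b)$ it meets every orbit, so $U=M$.
\QED

We shall need two classes of pairs $(h,F)$. In both of them we regard $F$ as the parameter.
\begin{itemize}
\item[(I)] $\Sigma=\Sf^2$, the function $h$ is fixed with $h+V^2h\not\equiv0$, and $F-\Phi/2$ ranges over the smooth odd functions.
\item[(II)] $h=2/K$ and $F=\pi/(2K^2)$, where $K$ ranges over the positive functions in $\mathcal K_\Phi$. Thus $h=\vartheta(F)$ for a fixed smooth function $\vartheta$.
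\end{itemize}
If $u$ is supported in a small disc $D$, then any $F$ in either class lies on a smooth curve $F_\sigma$ in that class with $F_\sigma=F+\sigma u$ on $D$. In class (I) we make the opposite change on $-D$. In class (II) we restore the flux by a change supported away from $D$. We call this curve the {\em variation by $u$}.

We now describe the variations to be used. Let $z$ be a point where $h\neq0$ and $h+V^2h\neq0$. Such points exist in class (I), and in class (II) every point is of this kind. By (\ref{eq:Yh}), there is $t_*>0$ such that for $0\le t\le t_*$ the curve $\pi(g_tz)$ is an embedded arc in a small disc, transverse to the direction $v$ of $g_tz$, and the lines
$$
\ell_t=dg_t^{-1}\big(\R\, V(g_tz)\big)\subset\xi_z
$$
rotate with nonzero speed and are pairwise distinct. The same $t_*$ works for nearby $F$.

Take coordinates $(s,y)$ in which $\pi(g_tz)=(t,0)$, so that $Xy\neq0$ at $g_tz$. Let $\chi$ be a cut-off function on $\R$ equal to $1$ near $0$. For $k\in\{2,3\}$, $t\in(0,t_*)$ and small $\delta>0$, put
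\begin{equation}
\label{eq:u}
u=y^k\,\chi\big((s-t)/\delta\big)\,\chi(y/\delta).
\end{equation}
The variation by $u$ has the following property.
\begin{itemize}
\item[$(*)$] For $0\le t'\le t_*$ the point $g_{t'}z$ does not move, and the $\sigma$-derivative at $\sigma=0$ of the $(k-1)$-jet of $g_{t'}$ at $z$ is $O(\delta)$.
\end{itemize}
In class (I) this is clear, because $h$ is fixed. In class (II), the field $Y_h$ depends only on the $1$-jet of $F$, and $\partial_\sigma Y_h=Y_{\vartheta'(F)u}$. Along the trajectory of $z$, the derivatives of the latter field of order less than $k-1$ vanish. Those of order $k-1$ are bounded independently of $\delta$, and vanish outside a time interval of length $O(\delta)$. So $(*)$ follows from the variational equations.

\begin{Lemma}
\label{L:generic}
In each of the classes {\rm (I)} and {\rm (II)}, conditions $M2)$ and $M3)$ hold on an open dense set.
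\end{Lemma}

\proof
Condition $M3)$ is open. To see that it is dense, assume that $F$ is not constant and take a component of a regular level $\{F=e\}$. In class (I) choose $e\neq\Phi/2$, so that this curve is disjoint from its antipodal image. On a thin annulus around the curve replace $F$ by $\nu(F)$, where $\nu$ is close to the identity and equal to it away from $e$. Restore oddness, or the flux, outside the annulus. The period function $T$ is replaced by $T/\nu'$, and a suitable $\nu$ makes its derivative at $e$ nonzero.

We turn to $M2)$. Take any nonempty open set of functions $F$, so small that the same $z$ and $t_*$ can be used throughout it. Let $E(F)$ be the linear span of the $1$-jets at $z$ of the fields $g_t^*Y_{XF}$, $0\le t<t_*$. Its dimension is bounded and lower semicontinuous in $F$, so it attains its maximum on a nonempty open subset. We claim that $M2)$ holds for every $F$ in this subset.

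The space $E(F)$ is spanned by the jets with $t\le t_0$, for some $t_0<t_*$. Take $t\in(t_0,t_*)$ and consider the variation by (\ref{eq:u}) with $k=3$. If $\delta$ is small, the jets at times up to $t_0$ are unchanged. So $E(F_\sigma)\supset E(F)$, and by maximality $E(F_\sigma)=E(F)$ for small $\sigma$. Therefore $E(F)$ contains the $\sigma$-derivative of the $1$-jet of $g_t^*Y_{XF_\sigma}$. We let $\delta\to0$ and use $(*)$, to find that $E(F)$ contains the $1$-jet of $g_t^*Y_{X(y^3)}$ at $z$.

By (\ref{eq:YF}), the field $Y_{X(y^3)}$ vanishes at $g_tz$, and its linearization there is
$$
W\longmapsto6(Xy)^2\,dy(W)\,V .
$$
On $\xi$ this is a nonzero nilpotent map with kernel $\R V$. Hence $\mathfrak g$ contains a field that vanishes at $z$ and whose linearization on $\xi_z$ is nilpotent with kernel $\ell_t$. Two different values of $t$ give two unipotent one-parameter groups with different fixed lines. These generate $SL(\xi_z)$.
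\QED

\section{High speeds}
\label{S:high}

In this section $\Sigma$ is the round sphere. The flux is arbitrary, and in particular it may be zero.

\begin{Theorem}
\label{T:high}
Let $\Phi\in\R$. There are an open dense set $\mathcal O\subset\mathcal K_\Phi$ and an upper semicontinuous function $c_0:\mathcal O\to[0,\infty)$ with the following properties.
\begin{itemize}
\item[$i)$] Let $K\in\mathcal O$, and let $(x,w)\in T\Sf^2$ satisfy $|w|>c_0(K)$. Then every $C^\infty$ neighbourhood of $K$ in $\mathcal K_\Phi$ contains a function $\widetilde K$ such that the $\widetilde K$-magnetic geodesic with initial data $(x,w)$ is closed.
\item[$ii)$] For every $K$ in a residual subset of $\mathcal O$ there is a residual set of speeds $c\in(c_0(K),\infty)$ for which the nondegenerate closed $K$-magnetic geodesics are dense in $\{(x,w)\in T\Sf^2~|~|w|=c\}$. In particular, for these $K$ the closed $K$-magnetic geodesics are dense in $\{(x,w)\in T\Sf^2~|~|w|\ge c_0(K)\}$.
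\end{itemize}
\end{Theorem}

\proof
Put $\eps=1/c$ and $f=\eps K$. If $\eps$ is small, locally uniformly in $K$, then $q_f>0$, and $f$ is of contact type by (\ref{eq:primitive}). We write $n=x\wedge v$ and split $K=K_e+K_o$ into its even and odd parts.

\medskip
We first expand the conjugate point map $\Cj=\Cj_{\eps K}$, which is smooth in $(\eps,z)$. All the remainders below are estimated in $C^1$, locally uniformly in $K$. At $\eps=0$ we have $\Cj_0(x,v)=(-x,-v)$. Since $\Cj$ preserves $\xi$, we can write
$$
\Cj_0^{-1}\Cj=\id+\eps Y_k+O(\eps^2)
$$
for some function $k$ on $M$. Let $\gamma(t)=x\cos t+v\sin t$. The component along $n$ of the unit speed magnetic geodesic issuing from $(x,v)$ solves $y''+y=\eps K(\gamma)+O(\eps^2)$, with zero initial data. Evaluating it at the conjugate time $\pi+O(\eps)$ and applying $\Cj_0^{-1}$, we obtain
$$
k(x,v)=-\int_0^\pi K(x\cos t+v\sin t)\sin t\,dt .
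$$
Let $k_e$ and $k_o$ be the contributions of $K_e$ and $K_o$ to $k$.

The involution $\Cj_0$ changes the sign of $\eta$, and $k\circ\Cj_0=k_e-k_o$. The involution $\iota\Cj_0(x,v)=(-x,v)$ preserves both $\eta$ and $k$. Therefore
$$
\Cj^2=\id+\eps Y_{2k_o}+O(\eps^2),\qquad(\iota\Cj)^2=\id+\eps Y_{2k}+O(\eps^2).
$$
Moreover, with $F=F_K$ as in (\ref{eq:Mel}),
$$
2k_o=-\int_0^{2\pi}K(\gamma(t))\sin t\,dt=-dF(n)\,v .
$$
Now we conjugate by the involution $\mathsf D(x,v)=(n,-v)$. It exchanges $x$ and $n$ and changes the sign of $\eta$, so it carries $Y_k$ to $Y_{-k\circ\mathsf D}$. We get
\begin{equation}
\label{eq:high}
\mathsf D\,(\iota\Cj)^2\Cj^{-2}\,\mathsf D=\id+\eps Y_h+O(\eps^2),\qquad
\mathsf D\,\Cj^{-2}\,\mathsf D=\id+\eps Y_{XF}+O(\eps^2),
\end{equation}
where
$$
h(x,v)=2\int_0^\pi K_e(n\cos t+v\sin t)\sin t\,dt .
$$
Since $Vv=n$ and $Vn=-v$, integration by parts gives
\begin{equation}
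\label{eq:Vh}
Vh=2\int_0^\pi K_e(n\cos t+v\sin t)\cos t\,dt,\qquad h+V^2h=4K_e(n).
\end{equation}

Thus $h$ depends only on $K_e$, while $F-\Phi/2$ depends only on $K_o$. The map $K_o\mapsto F-\Phi/2$ multiplies the spherical harmonics of odd degree $l$ by $2\pi\int_0^1P_l$, where $P_l$ is the Legendre polynomial. These numbers are nonzero and of exact order $l^{-3/2}$. So this map is an automorphism of the space of smooth odd functions, and $F$ can be varied freely in class (I).

\medskip
Next we show that $M1)$, $M2)$ and $M3)$ hold for a dense set of $K\in\mathcal K_\Phi$. At each point $z$, the linear map $K_e\mapsto(h(z),Vh(z))$ takes the even functions of zero mean onto $\R^2$. By the parametric transversality theorem, a small change of $K_e$ makes $0$ a regular value of $(h,Vh):M\to\R^2$. We fix such a function $K_e$. Then $N=\{h=Vh=0\}$ is a compact curve, possibly empty. Also $K_e\not\equiv0$, and so $h+V^2h\not\equiv0$ by (\ref{eq:Vh}).

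By (\ref{eq:YF}), the vector $Y_{XF}(z)$ is a surjective linear function of the $2$-jet of $F$ at $\pi(z)$. Tangency to $N$ is a condition of codimension $2$ along a curve. Hence, for generic $F$, the field $Y_{XF}$ is nowhere tangent to $N$, and every orbit of $\mathcal G$ contains a point outside $N$.

If $z\notin N$, the curve $\pi(g_tz)$ has nonzero velocity at $t=0$. We can choose six times $t_i$ such that the points $\pi(g_{t_i}z)$ are distinct and no two of them are antipodal. Then the map
$$
F\longmapsto\big(g_{t_i}^*Y_{XF}(z)\big)_{i=1}^6\in(T_zM)^6
$$
is onto, and the same times work for nearby $z$. The six-tuples that fail to span $T_zM$ form a finite union of submanifolds of codimension at least $4>\dim M$. By transversality and a countable covering of $M\setminus N$, for generic $F$ the space $\mathfrak g$ spans $T_zM$ at every $z\notin N$. So $M1)$ holds for generic $F$, and Lemma \ref{L:generic} gives $M2)$ and $M3)$.

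\medskip
We can now conclude. Let $c_0(K)$ be the infimum of the numbers $c_1>0$ for which $K$ has a neighbourhood $\mathcal N$ in $\mathcal K_\Phi$ such that $K'/c$ is admissible whenever $K'\in\mathcal N$ and $c>c_1$. This function is upper semicontinuous, so $\mathcal O=\{c_0<\infty\}$ is open. Suppose that $K$ satisfies $M1)$, $M2)$ and $M3)$. For any sequences $K_j\to K$ and $\eps_j\to0^+$, formula (\ref{eq:high}) and Lemma \ref{L:minimal} show that $\Gamma_{\eps_jK_j}$ is minimal for large $j$. Thus $K\in\mathcal O$, and $\mathcal O$ is dense.

For each fixed $c$, Lemma \ref{L:criterion} gives
\begin{equation}
\label{eq:dense}
P_{K/c}=M\quad\text{for a residual set of $K$ in the open set $\{c_0<c\}$.}
\end{equation}
To prove $i)$, put $c=|w|$ and $z=(x,w/c)$. By (\ref{eq:dense}) there are $K_j\to K$ and points $z_j\to z$ such that $z_j$ is periodic for $K_j/c$. Choose rotations $R_j\to\id$ of $\Sf^2$ that carry $z_j$ to $z$. Then $K_j\circ R_j^{-1}\to K$, and $z$ is periodic for each of these fields at speed $c$.

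To prove $ii)$, let $\{B_j\}$ be a countable base of nonempty open sets of $M$. The pairs $(K,c)$ with $P_{K/c}\cap B_j\neq\emptyset$ form an open set. By (\ref{eq:dense}), it is dense in the open set $\{(K,c)~|~c>c_0(K)\}$. We intersect over $j$ and apply the Kuratowski--Ulam theorem.
\QED

\section{Low speeds}
\label{S:low}

At low speeds the trajectories are close to small circles, and no assumption on the metric is needed. We state the result for positive fields. Negative fields are covered by reversing the orientation.

\begin{Theorem}
\label{T:low}
Let $\Sigma$ be a closed connected oriented Riemannian surface with $\chi(\Sigma)\neq0$, and let $\Phi>0$. There are an open dense subset $\mathcal O$ of $\{K\in\mathcal K_\Phi~|~K>0\}$ and a lower semicontinuous function $c_0:\mathcal O\to(0,\infty]$ with the following properties.
\begin{itemize}
\item[$i)$] Let $K\in\mathcal O$ and $0<c<c_0(K)$. Then every $C^\infty$ neighbourhood of $K$ in $\mathcal K_\Phi$ contains a function $\widetilde K$ whose closed magnetic geodesics are dense in $\{(x,w)\in T\Sigma~|~|w|=c\}$.
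\item[$ii)$] For every $K$ in a residual subset of $\mathcal O$ there is a residual set of speeds $c\in(0,c_0(K))$ for which the nondegenerate closed $K$-magnetic geodesics are dense in $\{(x,w)\in T\Sigma~|~|w|=c\}$. In particular, for these $K$ the closed $K$-magnetic geodesics are dense in $\{(x,w)\in T\Sigma~|~|w|\le c_0(K)\}$.
\end{itemize}
\end{Theorem}

\proof
Put $\eps=c$, $f=K/\eps$ and $r=1/K$. Then $q_f=K^2\eps^{-2}+O(\eps^{-1})$, and the primitive (\ref{eq:primitive}) has $\lambda(G_f)=a_KK\eps^{-2}+O(\eps^{-1})$, with $a_K\neq0$. So $q_f>0$ and $f$ is of contact type for small $\eps$, locally uniformly in $K$.

\medskip
We expand $\Cj=\Cj_f$. This map is not affected by a change of time. We may therefore use the field $G_f/f=V+\eps rX$, which is smooth up to $\eps=0$. Use normal coordinates centred at $x$, in which $J$ is multiplication by $i$ at the origin. The orbit of $(x,v)$ has direction $e^{it}v+O(\eps^2)$ and base point
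$$
x(t)=-i\eps\,r(x)\,(e^{it}-1)\,v+O(\eps^2).
$$
Differentiating with respect to the angle of $v$, we see that the value of $\eta$ on the transported vector $V$ is $\eps\,r(x)\sin t+O(\eps^2)$. After division by $\eps$ this has a simple zero near $t=\pi$. Hence $\Cj$ extends smoothly to $\eps=0$, where it equals $\iota$.

We have $x(\pi)=2\eps rJv+O(\eps^2)$. After a full turn we find the classical drift of the guiding centre,
$$
x(2\pi)=\eps\int_0^{2\pi}r(x(t))\,e^{it}v\,dt+O(\eps^3)=\pi\eps^2\,r\,J\nabla r+O(\eps^3).
$$
The second conjugate time is $2\pi+O(\eps)$, and this correction changes the component of the base point along $Jv$ only by $O(\eps^3)$.

The maps $\iota\Cj$ and $\Cj^2$ preserve $\xi$ and reduce to the identity at $\eps=0$. So the first nonzero term in the expansion of each of them is a contact vector field, determined by the displacement of the base point along $Jv$. It follows that
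\begin{equation}
\label{eq:low}
\iota\Cj=\id+\eps Y_h+O(\eps^2),\qquad\Cj^2=\id+\eps^2Y_{XF}+O(\eps^3),
\end{equation}
with $h=2r$ and $F=\pi r^2/2$. The remainders are estimated in $C^1$, locally uniformly in $K$. The pair $(h,F)$ belongs to class (II).

\medskip
We now show that $M1)$ holds on a dense set. The field $Y_h$ belongs to $\mathfrak g$ and is transverse to $\xi$. If $\mathfrak g$ does not span $T_zM$, there is a line $\ell\subset\xi_z$ such that
\begin{equation}
\label{eq:bad}
g_t^*Y_{XF}(z)\in\ell\oplus\R\, Y_h(z)\qquad\text{for all $t$.}
\end{equation}
The pairs $(z,\ell)$ form a compact manifold of dimension $4$.

Fix $F_0$ and a pair $(\bar z,\bar\ell)$, and use the notation of Subsection \ref{SS:minimal} at $\bar z$. Choose five distinct times $t_i\in(0,t_*)$ with $\ell_{t_i}\neq\bar\ell$. For $(F,z,\ell)$ near $(F_0,\bar z,\bar\ell)$, let $\zeta$ be a covector at $z$ with kernel $\ell\oplus\R\, Y_h(z)$, chosen to depend smoothly on this plane. Put
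$$
\Theta(F,z,\ell)=\Big(\zeta\big(g_{t_i}^*Y_{XF}(z)\big)\Big)_{i=1}^5\in\R^5 .
$$
Let $u_i$ be the function (\ref{eq:u}) with $k=2$ and $t=t_i$, and let $F_\sigma$, $\sigma\in\R^5$, be the variation of $F$ by $\sum\sigma_iu_i$. By (\ref{eq:YF}), the field $Y_{Xu_i}$ equals $2(Xy)^2V$ at $g_{t_i}\bar z$, and it vanishes at the other four points. In view of $(*)$, at $(F_0,\bar z,\bar\ell)$ the matrix $\partial\Theta/\partial\sigma$ differs by $O(\delta)$ from the diagonal matrix with entries
$$
2\,(Xy)^2\,\zeta\big(dg_{t_i}^{-1}V\big).
$$
These entries are nonzero because $\ell_{t_i}\neq\bar\ell$. We fix $\delta$ so small that the matrix is invertible.

It remains invertible for small $\sigma$, for $F$ near $F_0$, and for $(z,\ell)$ near a small compact neighbourhood $Q$ of $(\bar z,\bar\ell)$. For each such $F$, the zeros of $(\sigma,z,\ell)\mapsto\Theta(F_\sigma,z,\ell)$ form a manifold of dimension $4$. Its projection to the space $\R^5$ of parameters has measure zero. Thus the functions $F$ for which $\Theta$ has no zero on $Q$ are open and dense in a neighbourhood of $F_0$. For them, (\ref{eq:bad}) fails on $Q$. Finitely many sets $Q$ cover all the pairs $(z,\ell)$, so $F_0$ is a limit of functions satisfying $M1)$.

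\medskip
By Lemma \ref{L:generic}, all three conditions $M1)$, $M2)$, $M3)$ hold for a dense set of $K$. Let $c_0(K)$ be the supremum of the numbers $c_1\ge0$ for which $K$ has a neighbourhood $\mathcal N$ such that $K'/c$ is admissible whenever $K'\in\mathcal N$ and $0<c<c_1$. This function is lower semicontinuous. By (\ref{eq:low}) and Lemma \ref{L:minimal}, the open set $\mathcal O=\{c_0>0\}$ is dense. Now $i)$ follows from Lemma \ref{L:criterion}, and $ii)$ follows from the Kuratowski--Ulam theorem as in the proof of Theorem \ref{T:high}.
\QED

\begin{Remark}
For the fields and speeds in part $ii)$ of either theorem, the flow has no nonconstant $C^1$ first integral on any connected open invariant subset of the energy level. Indeed, the differential of a first integral vanishes on every nondegenerate closed orbit.
\end{Remark}

\end{document}
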